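\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\oO}{\overline{\Omega}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Well-Posedness of the Free Boundary Problem for Hydraulic Fractures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free boundary problem for the nonlocal degenerate equation $\partial_t w=\nabla\cdot(w^3\nabla(-\Delta)^{1/2}w)+Q$ in $\R^n$, where $w$ is required to vanish like the square root of the distance to the front. For $n=2$ this is the standard model of a planar fluid-driven crack in a solid of positive toughness. In every dimension we prove local existence and uniqueness of regular solutions for bounded cracks of arbitrary shape whose initial front is of class $C^{1+\beta}$. The front becomes smooth in time and space at once, and it is analytic if the source $Q$ is. Without a source, cracks that are nearly penny-shaped exist for all times and converge exponentially to a penny-shaped crack. We fix the domain by a von Mises transformation and work in norms that respect the scaling at the front. The linearized operator is of third order, but it is a product of two operators with a maximum principle. This leads to a Liouville theorem on the half space and to maximal regularity.
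\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The model}
The subject of this paper is the third order nonlocal equation
\begin{equation}\label{hf}\tag{hf}
\partial_t w=\nabla\cdot(w^3\,\nabla p)+Q,\qquad p=\Lambda w\qquad\text{in }\Omega(t)=\{w(t)>0\}.
\end{equation}
The unknown $w\ge0$ is defined on $[0,T]\times\R^n$, the source $Q=Q(y)$ is given, and
\[
\Lambda w(x)=(-\Delta)^{\frac12}w(x)=c_n\pv\int\frac{w(x)-w(y)}{|x-y|^{n+1}}\,dy=c_n\pv\int\frac{x-y}{|x-y|^{n+1}}\cdot\nabla w(y)\,dy .
\]

The equation describes a flat crack of opening $w$ in an impermeable elastic solid, filled with a viscous fluid at pressure $p$. The cubic mobility comes from Poiseuille's law, and $p=\Lambda w$ comes from linear elasticity. The case $n=2$ is a planar crack in a three-dimensional body. The case $n=1$ is the plane strain model of Khristianovic, Zheltov, Geertsma and de Klerk. We refer to the survey \cite{D16}. On the front $\Gamma(t)=\partial\Omega(t)$ one prescribes
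\begin{equation}\label{fc}\tag{fc}
|\nabla w^2|=1\qquad\text{and}\qquad w^3\,\nabla p=0 .
\end{equation}
The first condition means $w\sim\sqrt d$, where $d$ is the distance to the front. It says that the stress intensity factor equals the toughness of the solid, which is positive and has been scaled to one. As in \cite{IM15}, we impose it whichever way the front moves. It agrees with the irreversible form of Griffith's criterion as long as the front does not recede. For $Q=0$ the penny-shaped cracks
\[
w=\sqrt{(h_{R,y_0})_+}\,,\qquad h_{R,y_0}(y)=\frac{R^2-|y-y_0|^2}{2R},
\]
have constant pressure and are therefore stationary.

Replacing $\Lambda$ by $-\Delta$ gives the thin-film equation, and the toughness corresponds to a nonzero contact angle. Both equations degenerate at the free boundary and have no comparison principle. In \eqref{hf} the pressure is moreover nonlocal, and it is unbounded wherever the front moves.

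\subsection{The background}
Since the work of Spence and Sharp \cite{SS85}, a large formal and numerical literature has grown around \eqref{hf}--\eqref{fc}. The correct formulation of the front conditions has itself been debated there, see \cite{DP14}.

The rigorous theory was started by Imbert and Mellet. In \cite{IM11} they construct nonnegative weak solutions on a fixed interval, which corresponds to zero toughness, and they single out the free boundary problem with positive toughness as considerably harder. In \cite{IM15} they construct self-similar solutions of that problem for $n=1$. Weak solutions of fractional thin-film equations in several dimensions, without a toughness condition, are studied in \cite{SV20,DLST24}. We know of no uniqueness or front regularity theorem for \eqref{hf}--\eqref{fc} in any dimension, and of no existence theorem for a planar crack of general shape.

Much more is known for the thin-film equation, see for instance \cite{K11,De15,GP18}. Our starting point is the work of John \cite{J15} on linear mobility and zero contact angle. He applies a von Mises transformation to the power of the solution that vanishes linearly, and solves the resulting degenerate equation in spaces dictated by its scaling. He uses that the linear operator factors into two operators of lower order. Analyticity of the interface then follows by the parameter argument of Angenent \cite{A90} and Koch and Lamm \cite{KL12}. We carry this scheme over to \eqref{hf}. The Gaussian bounds of \cite{J15} are not available for a nonlocal operator, so the linear theory has to be built differently.

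Several other known ideas enter. One factor of our linear operator is $\Lambda$ acting on functions of size $d^{-1/2}$ with a local Neumann condition. This elliptic problem is studied in \cite{G14,RW24} and arises in the thin one-phase problem \cite{DSS14}. We prove estimates by blow-up as in \cite{S97,RS16}, use vector-valued multipliers as in \cite{Am97}, and treat the manifold of equilibria in the spirit of \cite{PSZ09}. The factor $l-1$ in \eqref{form} below is the one found by Gao and Rice \cite{GR87} for the stress intensity along a nearly circular static crack.

\subsection{Outline}
In section \ref{transformation} we write the graph of $h=w^2$ as a perturbation $u$ of a fixed graph. The problem becomes
\begin{equation}\label{pe}\tag{pe}
\partial_tu=F[u]\quad\text{in }\Omega,\qquad b[u]=0\quad\text{on }\Gamma=\partial\Omega,
\end{equation}
on a fixed domain. Section \ref{linear} contains the linear theory. In section \ref{main} we solve \eqref{pe} and return to the original variables.

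To state the results we need weighted H\"older spaces. For an open set $D$ put $d(x)=\operatorname{dist}(x,\partial D)$, and let $C^s_\sigma(D)$ be the space with norm
\[
\|f\|_{s,\sigma}=\sup_{x\in D}\,d(x)^{-\sigma}\,\|f(x+d(x)\,\cdot)\|_{C^s(B_{1/2})}.
\]
Any radius in $(0,1)$ in place of $\frac12$ gives an equivalent norm. All unweighted $C^s$ norms include the supremum norm.

\begin{defin}
Let $0<\beta<\frac12$. A \emph{profile of class $\beta$} is a function $h:\R^n\to\R$ such that $\{h>0\}\neq\emptyset$, $\limsup_{|y|\to\infty}h(y)<0$, $|\nabla h|=1$ on $\{h=0\}$, and
\[
\|h\|_{(\beta)}=\|h\|_{C^{1+\beta}(\R^n)}+\|D^2h\|_{C^{1+\beta}_{\beta-1}(\{h>0\})}<\infty .
\]
A \emph{regular solution} on $[0,T]$ is a function $w=\sqrt{h_+}$ with $h\in C([0,T];C^1(\R^n))$ such that, for some $\beta$, all $h(t)$ are profiles and $\sup_t\|h(t)\|_{(\beta)}<\infty$, and such that $w$ is of class $C^1$ and satisfies \eqref{hf} in $\{w>0\}$.
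\end{defin}

The negative values of $h$ play no role. No compatibility condition is hidden in this definition, and the initial speed of the front need not be finite.

\begin{thm}\label{thm1}
Let $n\ge1$ and $Q\in C^\infty(\R^n)$. For every profile $h_0$ there are $T>0$ and a regular solution on $[0,T]$ with $w(0)=\sqrt{(h_0)_+}$. Two regular solutions with the same initial value coincide as long as both exist.

Every regular solution satisfies \eqref{fc}. For $0<t<T$ its front is a smooth hypersurface in time and space, which is real analytic if $Q$ is, in particular if $Q=0$. At these times
\[
p=V\log d+O(1)\qquad\text{as }d\to0,
\]
where $V$ is the outward normal speed at a nearest point of the front.
\end{thm}

The solution depends smoothly on the initial value, see Theorem \ref{thm3}.

\begin{thm}\label{thm2}
Let $n\geq1$, $Q=0$, $0<\beta<\frac12$ and $M>0$. There are $\eps,\sigma_0,C>0$ with the following property. Let $h_0$ be a profile with $\|h_0\|_{(\beta)}\le M$, $\{h_0>0\}\subset B_2$ and $|h_0-h_{1,0}|\le\eps$ on $B_2$. Then the regular solution exists for all times, and
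\[
\sup_{\R^n}\,|w(t)^2-(h_{R,y_0})_+|\le Ce^{-\sigma_0t}
\]
for some $y_0$ and for the radius $R$ determined by the volume $\int w(0)$. The fronts converge to $\partial B_R(y_0)$ in $C^1$ at the same rate.
\end{thm}

Point sources, leak-off and zero toughness are not treated here. The longer proofs are collected in section \ref{proofs}.

\section{Transformation onto a fixed domain}\label{transformation}

Fix a profile $\rho$ of class $\beta$. Put $\Omega=\{\rho>0\}$ and $\Gamma=\partial\Omega$. Then $\rho\sim d$ in $\Omega$, and $\nu=\nabla\rho$ is the inner unit normal on $\Gamma$. Powers of $\rho$, and other functions on $\Omega$ to which we apply $\Lambda$, are extended by zero. We fix exponents
\[
0<\alpha<\gamma=\tfrac\beta2<\tfrac14,\qquad\kappa=\tfrac23\alpha .
\]
For $0<a\le\beta$ we use the following spaces of complex-valued functions, with their natural norms:
\begin{align*}
E^a&=\{u\in C^1(\oO)\mid D^2u\in C^{1+a}_{a-1}\},& Z^a&=C^{2+a}_{a-1/2},\\
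\cA^a&=\{e\in C(\oO)\mid\nabla e\in C^{1+a}_{a-1}\},& W^a&=C^{a}_{a-1/2}.
\end{align*}
The perturbation will lie in $E^a$, the pressure in $Z^a$ and the time derivative in $W^a$. We omit the index if $a=\alpha$. The space $\cA^a$ is an algebra contained in $C^a(\oO)$, and $E^a\subset C^{1+a}(\oO)$. The embedding $C^{s'}_{\sigma'}(\Omega)\subset C^s_\sigma(\Omega)$ is compact if $s'>s$ and $\sigma'>\sigma$.

\subsection{The coordinates}
Choose $N\in C_c^\infty(\R^n;\R^n)$ and $\chi\in C_c^\infty(\Omega)$ such that
\[
\omega=\chi+N\cdot\nabla\rho>0\quad\text{on }\oO .
\]
For example, take $N$ uniformly close to $\nabla\rho$ on $\oO$, and $\chi\geq 0$ large away from $\Gamma$. Note that $\omega\in\cA^\beta$. We describe $h$ by a function $u$ on $\oO$ through
\begin{equation}\label{mises}
h\circ\Phi=k,\qquad\text{where}\quad\Phi(x)=x-u(x)N(x),\quad k=\rho+\chi u .
\end{equation}
Near $\Gamma$ the function $u$ is the displacement of the level sets, and \eqref{mises} is a von Mises transformation along $N$. The term $\chi u$ takes care of the critical points of $\rho$. We write $\nabla_\Phi=(D\Phi)^{-T}\nabla$, $\Delta_\Phi=\nabla_\Phi\cdot\nabla_\Phi$ and
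\[
\omega[u]=\chi+N\cdot\nabla_\Phi k,\qquad b[u]=\frac{\nabla_\Phi k\cdot\nabla_\Phi k-1}{2\omega}\,\Big|_\Gamma .
\]

\begin{lemma}\label{change}
i) Let $u\in E^a$ be real and small in $C^1$, with $b[u]=0$. Then \eqref{mises} defines a profile $h$ of class $a$ with $\{h>0\}=\Phi(\Omega)$, and $\|h\|_{(a)}$ is bounded in terms of $\|u\|_{E^a}$.

ii) Every profile $h$ of class $\beta$ that is close to $\rho$ in $C^1(\R^n)$ satisfies \eqref{mises} with a unique small $u$. Moreover $b[u]=0$, and $\|u\|_{E^\beta}$ is bounded in terms of $\|h\|_{(\beta)}$.

Both correspondences are continuous in the $C^1$ norms.
\end{lemma}

\begin{proof}
For i), extend $u$ to $\R^n$ by a linear operator that is bounded in $C^1$ and in $C^{1+a}$, and put $h=k\circ\Phi^{-1}$. For ii), the derivative of $\rho(x)+\chi(x)u-h(x-uN(x))$ in $u$ is close to $\omega(x)>0$. So the implicit function theorem defines $u$ near $\oO$. In both cases $\Phi$ is a bi-Lipschitz map of $\Omega$ onto $\{h>0\}$, and it changes the distance to the boundary by a bounded factor. The bounds follow from the identity
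$\omega[u]\nabla u=(I-uDN)^T(\nabla h)\circ\Phi-\nabla\rho-u\nabla\chi$
and its first two derivatives.
\end{proof}

\subsection{Perturbations of a profile}
A change of variables shows that $p[u]=(\Lambda w)\circ\Phi$ is given by
\begin{equation}\label{pressure}
p[u](x)=c_n\pv\int_\Omega\frac{\Phi(x)-\Phi(y)}{|\Phi(x)-\Phi(y)|^{n+1}}\cdot e(y)\,\rho(y)^{-\frac12}dy,\qquad e=\tfrac12\Bigl(\frac\rho k\Bigr)^{\frac12}\det D\Phi\;\nabla_\Phi k .
\end{equation}
Since the kernel is odd, the principal value may be taken over $|x-y|>\eps$. Differentiating \eqref{mises} in time gives $(\partial_th)\circ\Phi=\omega[u]\,\partial_tu$. Hence \eqref{hf} and the toughness condition turn into \eqref{pe}, with
\[
F[u]=\frac2{\omega[u]}\Bigl(k^2\Delta_\Phi p[u]+\tfrac32k\,\nabla_\Phi k\cdot\nabla_\Phi p[u]+k^{\frac12}\,Q\circ\Phi\Bigr).
\]

By scaling alone one expects $p\sim d^{-1/2}$. The next lemma says that this leading term cancels.

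\begin{lemma}\label{singular}
Let $0<a\le\gamma$ and $K(\xi,\xi')=\Pi(\xi,\xi')\,(\xi\cdot\xi)^{-\frac{n+m}2}$, where $\xi\in\C^n$ and $\Pi$ is a homogeneous polynomial of odd degree $m$. Let $e\in\cA^a$, and let $\Psi=(\Phi,\psi)$ have components in $E^a$, where $\Phi-\mathrm{id}$ has Lipschitz constant at most $\frac14$. Then
\[
x\mapsto\pv\int_\Omega K\bigl(\Psi(x)-\Psi(y)\bigr)\,e(y)\,\rho(y)^{-\frac12}\,dy
\]
belongs to $Z^a$. Its norm is bounded in terms of the norms of $\Psi$ and $e$.
\end{lemma}

The linearization of $F$ is built from the two operators
\[
\cM q=-\rho^{\frac12}\,\nabla\cdot(\rho^{\frac32}\nabla q),\qquad
\cP u(x)=c_n\pv\int_\Omega\frac{u(x)-u(y)}{|x-y|^{n+1}}\,\omega(y)\rho(y)^{-\frac12}\,dy .
\]
For $a\le\gamma$ we have $\cM:Z^a\to W^a$, and $\cP:E^a\to Z^a$ by Lemma \ref{singular} with $\Psi=(\mathrm{id},u)$. We put
\[
A=\omega^{-1}\cM\cP,\qquad L=-F'[0],\qquad\bb=b'[0].
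\]

\begin{lemma}\label{nonlinearity}
Let $0<a\le\gamma$. On small balls around $0$, the maps $p:E^a\to Z^a$, $b:E^a\to C^a(\Gamma)$ and $b:C^1(\oO)\to C(\Gamma)$ are bounded and holomorphic. The map $F:E^a\to W^a$ is smooth with bounded derivatives on a small real ball, and analytic if $Q$ is. The operator $L-A:E\to W$ is compact, and
\[
\bb u=\partial_\nu u+\omega^{-1}(\nu\cdot DN\,\nu)\,u .
\]
\end{lemma}

\begin{proof}
For complex $u$ we read $|\xi|^2$ as $\xi\cdot\xi$ in \eqref{pressure}. The map $u\mapsto e\in\cA^a$ is holomorphic, since $k=\rho$ near $\Gamma$. By Lemma \ref{singular}, $p$ is bounded with values in $Z^a$. Each value $p[u](x)$ is holomorphic in $u$, hence so is $p$. The statements on $b$ and $\bb$, and the regularity of $F$, follow from the explicit formulas.

To compute $p'[0]$, let $w_s$ correspond to $su$ for real $u$, and put $m=\omega\rho^{-1/2}$. Differentiate $\int w_s\varphi=\int_\Omega k^{1/2}\,\varphi\circ\Phi\,\det D\Phi$ at $s=0$ and integrate by parts. This gives $\partial_sw_s|_{s=0}=\frac12mu$ in the sense of distributions. Therefore $p'[0]u=\frac12\Lambda(mu)-uN\cdot\nabla p[0]$ in $\Omega$. Since $\Lambda(mu)=\cP u+u\Lambda m$, we obtain
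\begin{equation}\label{dp}
p'[0]u=\tfrac12\cP u+u\,p'[0]1,\qquad p'[0]1=\tfrac12\Lambda m-N\cdot\nabla p[0].
\end{equation}
Both $p[0]$ and $p'[0]1$ lie in $Z^\gamma$ by the first part. Thus $(L-A)u$ is a sum of products of fixed elements of $W^\gamma$ with $u$, $\nabla u$ or $\rho D^2u$. These three are bounded in $C^\gamma_0$ by $\|u\|_E$. So $L-A$ maps $E$ into $W^\gamma$, which is compactly embedded in $W$.
\end{proof}

\section{The linear degenerate equation}\label{linear}

\subsection{Preliminaries}\label{prelim}
We use two results of Ros-Oton and Serra.
\begin{enumerate}
\item[(R1)] \cite[Propositions 3.1 and 3.2]{RS17} Let $0<a\le\beta$ and $|q|\le d^{a-1/2}$ in $\Omega$. Let $\phi$ be the Green potential of $q$, so that $\Lambda\phi=q$ in $\Omega$ and $\phi=0$ outside. Then $\phi$ is continuous, and for each $z\in\Gamma$ there is $c_z$ with $|c_z|\le C$ and $|\phi(x)-c_z\rho(x)^{1/2}|\le C|x-z|^{1/2+a}$.
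\item[(R2)] \cite[Theorem 4.1]{RS16} Let $\phi\in C(\R^n)$ vanish outside $H=\{x_n>0\}$, with $\Lambda\phi=0$ in $H$ and $|\phi|\lesssim(1+|x|)^s$ for some $s<1$. Then $\phi$ is a multiple of $(x_n)_+^{1/2}$.
\end{enumerate}
The constants in \cite{RS17} also involve $\sup|\phi|$. This is bounded here, because the Green function of $\Omega$ is dominated by that of a ball.

Every point of $\oO$ lies within distance $s\le1$ of a ball of radius $cs$ on which $d\ge cs$. Averaging $u$ and $\nabla u$ over this ball against a bump function gives
\begin{equation}\label{interp}
\|u\|_{C^0}\lesssim s^{\alpha-\frac12}\|u\|_W+s\|u\|_E,\qquad\|u\|_{C^1}\lesssim s^{\alpha-\frac32}\|u\|_W+s^\alpha\|u\|_E .
\end{equation}
In particular $\|u\|_{C^1}\lesssim\|u\|_W^\kappa\|u\|_E^{1-\kappa}$.

We treat $D=\Omega$ and $D=H$ together. In statements about $\cP$ and $A$ on $\Omega$, the weight $\omega$ may be any positive element of $\cA^\beta$. On $H$ we take $\rho=x_n$ and $\omega=1$. Put
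\[
[u]=\|D^2u\|_{1+\alpha,\alpha-1},\qquad|u|_*=\|D^2u\|_{0,\alpha-1}+\|u\|_{C^1(\overline D)},
\]
where \emph{the last term is omitted if $D=H$}. Let $E(H)=\{u\in C^1(\overline H)\mid[u]<\infty\}$. In both cases the $C^\alpha$ seminorm of $\nabla u$ on $\overline D$ is at most $C|u|_*$.

For a smooth odd kernel $K_0$, homogeneous of degree $-n$, we have
\begin{equation}\label{cancel}
\pv\int_HK_0(x-y)\,y_n^{-\frac12}\,dy=c\,\pv\int_0^\infty\frac{y_n^{-1/2}}{x_n-y_n}\,dy_n=0\qquad(x\in H).
\end{equation}
So on $H$ the operator $\cP$ annihilates affine functions. Also $\Lambda(x_n)_+^{1/2}=0$ in $H$, and by differentiation $\Lambda(x_n)_+^{-1/2}=0$. Hence $\cP u=\Lambda(x_n^{-1/2}u)$ on $H$.

To zoom in at $x_0\in D$, put $r=d(x_0)$ and
\[
U(z)=r^{-1-\alpha}u(x_0+rz),\qquad\rho_r(z)=r^{-1}\rho(x_0+rz),\qquad\omega_r(z)=\omega(x_0+rz).
\]
Let $\cP_r$ and $A_r$ be the operators built from $\rho_r$ and $\omega_r$. The equation $(\lambda+A)u=f$ becomes
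\begin{equation}\label{scaled}
(\mu+A_r)U=r^{\frac12-\alpha}f(x_0+r\,\cdot),\qquad\mu=\lambda r^{\frac32}.
\end{equation}
This scaling preserves $[u]$ and $\|f\|_W$. Fix $0\le\varphi\in C_c^\infty(B_{1/4})$ with integral one. We split
\[
U=\ell+v,\qquad\ell\text{ affine},\qquad\int\varphi\,v=0,\quad\int\varphi\,\nabla v=0 .
\]
Then, for $R\ge1$,
\begin{equation}\label{growth}
|v(z)|\lesssim|u|_*(1+|z|)^{1+\alpha},\qquad\int_{B_R}\rho_r^{-\frac12}\lesssim R^{n-\frac12}.
\end{equation}
Finally, $\eta\in C_c^\infty(B_{1/2})$ denotes a cut-off function with $\eta=1$ on $B_{1/3}$.

\subsection{Local estimates}
On balls whose radius is comparable to their distance from the boundary, $\cP$ is a multiple of $\Lambda$ up to smoother terms.

\begin{lemma}\label{local}
i) For $u\in E(D)$ and $x_0\in D$ we have
\[
\|\cP_rU-\omega_r\rho_r^{-\frac12}\Lambda(\eta v)\|_{C^{2+\gamma}(B_{1/4})}\lesssim|u|_*+\|v\|_{C^3(B_{1/2})}.
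\]
ii) Let $[u_j]+|u_j|_*$ be bounded, and zoom in at points $x_j$. If $D=\Omega$, assume $r_j=d(x_j)\to0$. Along a subsequence and after a rigid motion, $\rho_{r_j}\to z_n$ in $C^1_{loc}(\R^n)$ and $v_j\to v\in E(H)$ in $C^3_{loc}(H)$. Moreover $\omega_{r_j}^{-1}\cP_{r_j}U_j\to\cP v$ and $A_{r_j}U_j\to Av$ locally uniformly, where the limit operators are those of $H$.
\end{lemma}

\begin{lemma}\label{interior}
For $\re\lambda\ge0$ and $u\in E(D)$ we have $|\lambda|\|u\|_W+[u]\lesssim\|(\lambda+A)u\|_W+|u|_*$.
\end{lemma}

The term $\|D^2u\|_{0,\alpha-1}$ in $|u|_*$ scales like $[u]$ and cannot be absorbed. Removing it is the main task of this section.

\subsection{The two factors}
\begin{lemma}\label{maximum}
Let $q\in Z(D)$ and $|\cM q|\le M\rho^\sigma$.
\begin{enumerate}
\item[i)] If $D=H$ and $-\frac12<\sigma<0$, then $|q|+x_n|\nabla q|\le C_\sigma Mx_n^\sigma$.
\item[ii)] If $D=\Omega$, $\sigma>-\frac12$ and $\sigma\ne0$, then $|q|+\rho|\nabla q|=O(1+\rho^\sigma)$.
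\end{enumerate}
Moreover, $\cM:Z(\Omega)\to W(\Omega)$ is a Fredholm operator of index zero.
\end{lemma}

\begin{proof}
We may assume that $q$ is real. The gradient bounds follow from the bounds on $q$ by interior estimates. We have
\[
\cM\rho^s=-s\rho^s\bigl((s+\tfrac12)|\nabla\rho|^2+\rho\Delta\rho\bigr),
\]
and the bracket tends to $s+\frac12$ at the boundary. Put $s=\alpha-\frac12$. On $H$ the function $\psi=x_n^s(x_n^{-\delta}+|x|^\delta)$ satisfies $\cM\psi>0$ for small $\delta>0$. For every $\eps>0$, the function $\pm q-C_\sigma Mx_n^\sigma-\eps\psi$ is then a subsolution which is negative outside a compact subset of $H$. This proves i). For ii) we argue in a collar of $\Gamma$, with $\psi=\rho^{s-\delta}$ and the barrier $C\rho^\sigma$ if $\sigma<0$, or $C(1-\rho^\sigma)$ if $\sigma>0$.

Choose $0\le c\in C_c^\infty(\Omega)$ so large that $(\cM+c)\rho^{s'}\gtrsim\rho^{s'}$ in $\Omega$ for $s'=s$ and $s'=s-\delta$. The second barrier shows that $\cM+c:Z\to W$ is injective. Solving Dirichlet problems on an exhaustion of $\Omega$, with the first barrier and interior Schauder estimates, shows that it is onto. Multiplication by $c$ is compact.
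\end{proof}

The Martin kernel of $\Lambda$ on $H$ is $x_n^{-1/2}$ times the classical Poisson kernel. In our setting this well-known fact takes the following form.

\begin{lemma}\label{harmonic}
A function $v\in E(H)$ satisfies $\cP v=0$ if and only if $\Delta v=0$.
\end{lemma}

This lets us compare $\cP$ with the classical Neumann problem.

\begin{prop}\label{fredholm}
For every $\lambda\in\C$, the operator $(\lambda+L,\bb):E\to W\times C^\alpha(\Gamma)$ is Fredholm of index zero.
\end{prop}

\subsection{Resolvent estimates}
Under the Neumann condition, both factors are formally symmetric and nonnegative for the measure $x_n^{-1/2}dx$. This is the reason for the following Liouville theorem.

\begin{prop}\label{liouville}
Let $\re\mu\ge0$ and $\mu\ne0$. If $U\in E(H)$ solves
\begin{equation}\label{model}
(\mu+A)U=0\ \text{ in }H,\qquad\partial_nU=0\ \text{ on }\partial H,
\end{equation}
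then $U=0$.
\end{prop}

\begin{prop}\label{resolvent}
There is $\lambda_0>0$ such that $(\lambda+L,\bb)$ has an inverse $\cR(\lambda)$ whenever $\re\lambda\ge-1$ and $|\lambda|\ge\lambda_0$. For these $\lambda$, the function $u=\cR(\lambda)(f,g)$ satisfies
\begin{equation}\label{re}\tag{re}
|\lambda|\,\|u\|_W+\|u\|_E\le C\bigl(\|f\|_W+\|g\|_{C^\alpha(\Gamma)}+|\lambda|^\kappa\|g\|_{C(\Gamma)}\bigr).
\end{equation}
\end{prop}

\subsection{The spaces $X$ and $Y$}
For $0<\theta<\frac12$ and $I=[0,T]$ we define
\begin{align*}
X^\theta&=C^{1+\theta}(I;W)\cap C^\theta(I;E)\cap C^{\theta+\kappa}(I;C^1(\oO)),\\
Y^\theta&=C^\theta(I;W)\times\bigl(C^\theta(I;C^\alpha(\Gamma))\cap C^{\theta+\kappa}(I;C(\Gamma))\bigr).
\end{align*}
Membership in the third space of $X^\theta$ follows from the first two, by \eqref{interp} applied to second differences in time. Let $X_0^\theta$ be the subspace where $u(0)=\partial_tu(0)=0$, and let $Y_0^\theta$ be the subspace of data that vanish at $t=0$.

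\begin{prop}\label{maxreg}
The operator $\cL=(\partial_t+L,\bb):X^\theta_0\to Y^\theta_0$ is an isomorphism. Its inverse is bounded uniformly for $T\le1$.
\end{prop}

\section{Main results}\label{main}

\subsection{Nonlinear estimates}
Solutions of \eqref{pe} are real-valued from now on. To study the front we introduce a parameter $\pi=(\tau,\zeta)\in\R\times\R^n$ near $\pi_0=(1,0)$. A function $w$ solves \eqref{hf} if and only if
\begin{equation}\label{shift}
w^\pi(t,y)=w(\tau t,y+t\zeta)
\end{equation}
solves the equation whose transformed form is $\partial_tu=F_\pi[t,u]$. Here
\[
F_\pi[t,u]=\tau F[u]+\omega[u]^{-1}\,\zeta\cdot\nabla_\Phi k,\qquad\text{with $Q$ replaced by $Q(\cdot+t\zeta)$}.
\]
Put $\cG_\pi(u)=(\partial_tu-F_\pi[t,u],\,b[u])$ and $\tn u=\|u\|_{C^\theta(I;E)}+\|u\|_{C^{\theta+\kappa}(I;C^1)}$.

A map between Banach spaces with bounded derivatives of all orders acts smoothly on H\"older continuous curves. A bounded holomorphic map acts holomorphically. By Lemma \ref{nonlinearity}, the map $(u,\pi)\mapsto\cG_\pi(u)\in Y^\theta$ is therefore smooth for $u\in X^\theta$ with $\sup_t\|u(t)\|_E$ small, and analytic if $Q$ is. The product rule for H\"older norms gives
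\begin{equation}\label{nonlin}
\|\cG_\pi'(u)-\cL\|_{X^\theta\to Y^\theta}\lesssim\tn u+|\pi-\pi_0|
\end{equation}
when the right-hand side is small, uniformly for $T\le1$. If $\theta<\theta'$, then also
\begin{equation}\label{small}
\tn u\lesssim\|u(0)\|_E+T^{\theta'-\theta}\|u\|_{X^{\theta'}}.
\end{equation}

The gap between $\alpha$ and $\gamma$ takes the place of compatibility conditions.

\begin{lemma}\label{extension}
Let $\theta'=(\gamma-\alpha)/18$. There is a bounded linear map $S:W^\gamma\to X^{\theta'}$ with $Sf(0)=0$, $\partial_tSf(0)=f$, and $Sf(t)=0$ for $t\ge1$.
\end{lemma}

\begin{proof}
Let $J_sf$ be obtained by cutting $f$ off at distance $s$ from $\Gamma$ and mollifying at scale $s^2$. If $\|f\|_{W^\gamma}=1$ and $s$ is small, then $\|f-J_sf\|_W\lesssim s^{\gamma-\alpha}$ and $\|J_sf\|_E\lesssim s^{-9}$. Take $s_j=c\,2^{-j/18}$, $f_0=J_{s_0}f$ and $f_j=(J_{s_j}-J_{s_{j-1}})f$. With a one-dimensional cut-off $\eta$, the functions $u_j=t\,\eta(2^jt)f_j$ satisfy, by \eqref{interp},
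\begin{equation}\label{dyadic}
2^j\|\partial_t^iu_j\|_W+2^{j\kappa}\|\partial_t^iu_j\|_{C^1}+\|\partial_t^iu_j\|_E\lesssim2^{j(i-\theta')}\qquad(i=0,1,2).
\end{equation}
Hence $Sf=\sum_ju_j$ belongs to $X^{\theta'}$ and has the required properties.
\end{proof}

\begin{thm}\label{thm3}
Let $0<\theta<\theta'$. There are $\eps,T>0$ such that, for $\|u_0\|_{E^\gamma}+|\pi-\pi_0|<\eps$, the problem
\[
\partial_tu=F_\pi[t,u],\qquad b[u]=b[u_0],\qquad u(0)=u_0
\]
has a solution $u^\pi\in X^\theta$ with $\tn{u^\pi}$ small. It depends smoothly on $(u_0,\pi)$, and analytically if $Q$ is analytic.
\end{thm}

\begin{proof}
Put $u_*=u_0+SF_\pi[0,u_0]$. For small $v\in X_0^\theta$ let
\[
G(v)=\cG_\pi(u_*+v)-(0,b[u_0])\in Y_0^\theta .
\]
Since $G(0)$ is bounded in $Y^{\theta'}$ and vanishes at $t=0$, we have $\|G(0)\|_{Y^\theta}\lesssim T^{\theta'-\theta}$. By \eqref{nonlin} and \eqref{small}, $\|G'(v)-\cL\|\lesssim\eps+T^{\theta'-\theta}+\|v\|_{X^\theta}$. Proposition \ref{maxreg} shows that $v\mapsto v-\cL^{-1}G(v)$ is a contraction of a small ball if $\eps$ and $T$ are small. The implicit function theorem gives the dependence on $(u_0,\pi)$.
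\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
\emph{Existence:} Apply Theorem \ref{thm3} with $\rho=h_0$, $u_0=0$ and $\pi=\pi_0$, and then Lemma \ref{change} i).

\medskip
\emph{Uniqueness:} Let $w$ be a regular solution of class $\beta$. Fix a time $t_0$ and take $\rho=h(t_0)$. For $t$ near $t_0$, Lemma \ref{change} ii) yields $u(t)$, bounded in $E^\beta$ and continuous in $C^1$, with $u(t_0)=0$. Interpolation on the balls $B_{d(x)/2}(x)$ gives $\|u\|_{E^\gamma}\lesssim\|u\|_{C^1}^\delta\|u\|_{E^\beta}^{1-\delta}$ for some $\delta>0$. So $u$ is continuous in $E^\gamma$. It solves \eqref{pe} pointwise, and hence it is $C^1$ in time with values in $W$. By \eqref{interp} it is H\"older continuous with values in $C^1$, and therefore with values in $E$. Then $\partial_tu=F[u]$ is H\"older continuous in $W$. Thus $u\in X^{\theta''}$ near $t_0$ for some $\theta''>0$.

Let $\tilde w$ be a second regular solution with $\tilde w(t_0)=w(t_0)$. We may assume that it has the same $\beta$ and $\theta''$. Take $\theta<\theta''$. On $[t_0,t_0+T]$ we have $u-\tilde u\in X_0^\theta$ and $\cG_{\pi_0}(u)=\cG_{\pi_0}(\tilde u)$. Proposition \ref{maxreg}, \eqref{nonlin} and \eqref{small} give
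\[
\|u-\tilde u\|_{X^\theta}\lesssim T^{\theta''-\theta}\|u-\tilde u\|_{X^\theta}.
\]
So the solutions agree for a short time after $t_0$. By continuity they agree as long as both exist.

Since $p[u]\in Z$, we have $w^3\nabla p=O(d^\alpha)$ and $\partial_tw=O(d^{\alpha-1})$, locally uniformly in time. This proves \eqref{fc} and the volume balance $\frac d{dt}\int w=\int_{\Omega(t)}Q$.

\medskip
\emph{Regularity of the front:} Let $0<t_0<T$, and keep $\rho=h(t_0)$. For small $s>0$, Theorem \ref{thm3} applies to $u_0=u(t_0-s)$ on an interval longer than $s$. Shift time so that $t_0=s$. Let $w^\pi$ correspond to $u^\pi$. Then $w^\pi(t/\tau,y-t\zeta/\tau)$ is a regular solution with the same initial value as $w$. By uniqueness \eqref{shift} holds. For $x_0\in\Gamma$ it follows that
\[
x_0+s\zeta-u^\pi(s,x_0)\,N(x_0)\in\Gamma(\tau s),\qquad u^{\pi_0}(s,x_0)=0 .
\]
Near $(t_0,x_0)$, each line in the direction $N(x_0)$ meets the front exactly once. Restricting to $\zeta\perp N(x_0)$, we see that the front is the graph of the function $\pi\mapsto u^\pi(s,x_0)$ in affine coordinates. This function is smooth, and analytic if $Q$ is.

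\medskip
\emph{The pressure:} Since $u^{(\tau,0)}(s)=u(\tau s)$, we have $\partial_tu(t_0)\in E$. Thus $V=\partial_th(t_0)=\omega\,\partial_tu(t_0)$ belongs to $\cA^\alpha$. On $\Gamma$ it is the outward normal speed. At time $t_0$ the equation reads $\cM p=-\frac12V+\rho^{1/2}Q$, while $\cM\log\rho=-\frac12|\nabla\rho|^2-\rho\Delta\rho$. Hence $\cM(p-V\log\rho)=O(\rho^{\alpha/2})$. By Lemma \ref{maximum} ii), $p-V\log\rho$ is bounded. Since $V\in C^\alpha(\oO)$ and $\rho\sim d$, this is the stated expansion. \qed

\subsection{Proof of Theorem \ref{thm2}}\label{ball}
Let $\rho=h_{1,0}$ near $\overline{B_1}$. Take $\chi=1$ near the origin and $N=-(1-\chi)x/|x|^2$ near $\overline{B_1}$, so that $\omega=1$. In $B_R$ the function $\Lambda(R^2-|x|^2)_+^{1/2}$ is a positive constant independent of $R$. Hence $p_0=p[0]$ is a positive constant, and differentiation in $R$ gives $\Lambda\rho^{-1/2}=0$ in $\Omega$. By \eqref{dp} and Lemma \ref{nonlinearity},
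\[
\cP u=\Lambda(\rho^{-\frac12}u),\qquad L=\cM\cP,\qquad\bb u=\partial_\nu u+u .
\]
The derivatives of $h_{R,y_0}$ with respect to $(R,y_0)$ at $(1,0)$ span
\[
\cN=\operatorname{span}\{1-\rho,\,x_1,\dots,x_n\}.
\]
So the nearby penny-shaped cracks are described by a smooth map $\xi\mapsto\bar u(\xi)\in E$, defined near $0\in\cN$, with $\bar u(0)=0$, $\bar u'(0)=\mathrm{id}$, $F[\bar u]=0$ and $b[\bar u]=0$.

\begin{lemma}\label{spectrum}
In this situation $\cR(\lambda)$ extends meromorphically to $\C$. There is $\sigma_0\in(0,\frac12)$ such that the only pole in $\re\lambda\ge-2\sigma_0$ is $\lambda=0$. It is simple, and its residue $\cR_{-1}$ takes values in $\cN$.
\end{lemma}

Take $I=[0,\infty)$ and $\theta<\theta'$. Let $\vartheta$ be smooth, with $\vartheta=0$ near $t=0$ and $\vartheta=1$ for $t\ge1$. We claim that
\begin{equation}\label{global}
\cN\times e^{-\sigma_0t}X_0^\theta\ni(\xi,v)\mapsto\cL(\vartheta\xi+v)\in e^{-\sigma_0t}Y_0^\theta
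\end{equation}
is an isomorphism. It is injective by Proposition \ref{maxreg}, applied on successive intervals. Given data $(f,g)$, extend them by zero to $t<0$. The first step in the proof of Proposition \ref{maxreg}, on the line $\re\lambda=-\sigma_0$, yields a solution $u\in e^{-\sigma_0t}X^\theta(\R)$. By the Paley--Wiener theorem, the multiplier $\cR(\lambda)-\lambda^{-1}\cR_{-1}$ preserves support in $[0,\infty)$. On this line $\lambda^{-1}$ acts as $-\int_t^\infty$. Hence $u=-\xi$ for $t\le0$, where $\xi=\cR_{-1}\int_0^\infty(f,g)\,dt\in\cN$. Then $u+\xi$ is a solution of the required form, and the claim follows.

For small $u_0\in E^\gamma$ we now put
\[
u=(1-\vartheta)u_0+SF[u_0]+\vartheta\,\bar u(\xi)+v,\qquad G(u_0,\xi,v)=\cG_{\pi_0}(u)-\bigl(0,(1-\vartheta)b[u_0]\bigr).
\]
For $t\ge1$ we have $F[u]=\int_0^1F'[\bar u(\xi)+sv]\,v\,ds$, and likewise for $b$. So $G$ is smooth with values in $e^{-\sigma_0t}Y_0^\theta$. It vanishes at the origin, where its derivative in $(\xi,v)$ is \eqref{global}. The implicit function theorem solves $G=0$ for all small $u_0$. If $b[u_0]=0$, we obtain a global solution of \eqref{pe} with $\|u(t)-\bar u(\xi)\|_E\lesssim e^{-\sigma_0t}\|u_0\|_{E^\gamma}$.

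Let $h_0$ be as in the theorem. After changing its negative values, it is close to $\rho$ in $C^1(\R^n)$ by interpolation. The corresponding $u_0$ is small in $C^1$ and bounded in $E^\beta$, hence small in $E^\gamma$. The convergence statements follow from \eqref{mises}, and $R$ is determined by conservation of volume. \qed

\section{The proofs}\label{proofs}

We start with the singular integrals.

\begin{proof}[Proof of Lemma \ref{singular}]
\emph{Step 1.} Let $\Psi\in C^{3+a}(B_{3/4})$ satisfy the Lipschitz condition of the lemma, and let $e\in C^{2+a}$ be supported in $B_{1/2}$. We show that
\[
\mathcal T(z)=\pv\int K(\Psi(z)-\Psi(y))\,e(y)\,dy
\]
belongs to $C^{2+a}(B_{1/4})$ and is a Lipschitz function of $(\Psi,e)$ on bounded sets. Substitute $y=z-y'$ and differentiate in $z$, or along a segment $\Psi+s\dot\Psi$. This produces integrals of the same form, with $\Psi$ enlarged by $\partial\Psi$ or by $\dot\Psi$. So it suffices to bound $\mathcal T$ in $C^a$ for $\Psi\in C^{1+a}$ and $e\in C^a$.

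Let $K_z(y')=K(D\Psi(z)y')\,e(z)$. The integrand differs from the odd kernel $K_z(z-y)$ by $O(|z-y|^{a-n})$, so $\mathcal T$ is bounded. Fix $z_0$ and a small $s$, and put
\[
K^\sharp(z,y)=K(\Psi(z)-\Psi(y))\,e(y)-K_{z_0}(z-y),\qquad|z-z_0|\le s .
\]
The kernel $K_z-K_{z_0}$ is odd and of size $s^a|y'|^{-n}$. Hence $\pv\int_{B_{2s}(z_0)}K^\sharp dy=O(s^a)$. Outside $B_{2s}(z_0)$ we have $|\nabla_zK^\sharp|\lesssim|y-z_0|^{a-n-1}$, so this part of the integral varies by $O(s^a)$. Finally, $\pv\int_{B_{3/4}}K_{z_0}(z-y)\,dy$ is Lipschitz in $z\in B_{1/4}$. Thus $|\mathcal T(z)-\mathcal T(z_0)|\lesssim s^a$.

\emph{Step 2.} Zoom in at $x_0$, with $\Psi_r=r^{-1}(\Psi(x_0+r\,\cdot)-\Psi(x_0))$ and $e_r=e(x_0+r\,\cdot)$. We have to show that
\[
\pv\int K(\Psi_r(z)-\Psi_r(y))\,e_r(y)\,\rho_r(y)^{-\frac12}dy=O(r^a)\quad\text{in }C^{2+a}(B_{1/4}).
\]
We split the integral with $\eta(y)$ and $1-\eta(y)$. If $r$ is bounded below, Step 1 and the integrability of $\rho^{-1/2}$ suffice. Let $r$ be small, and let $\bar\Psi$ and $\bar\rho$ be the first order Taylor polynomials of $\Psi_r$ and $\rho_r$ at $0$. By \eqref{cancel}, the integral with $(\bar\Psi,e(x_0),\bar\rho)$ in place of $(\Psi_r,e_r,\rho_r)$ vanishes. We subtract it.

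On $B_{3/4}$ the two triples differ by $O(r^a)$ in $C^{3+a}\times C^{2+a}\times C^{2+a}$. So the parts with $\eta$ differ by $O(r^a)$, by Step 1. In the other part consider a dyadic shell $|y|\sim R\gtrsim1$. For $y$ in the rescaled domain and $i\le3$,
\[
\bigl|D_z^i\bigl(K(\Psi_r(z)-\Psi_r(y))e_r(y)-K(\bar\Psi(z)-\bar\Psi(y))e(x_0)\bigr)\bigr|\lesssim(rR)^aR^{-n}.
\]
Moreover
\begin{equation}\label{weights}
\int_{B_R}|\rho_r^{-\frac12}-\bar\rho^{-\frac12}|\lesssim(rR)^{\gamma}R^{n-\frac12}.
\end{equation}
For $rR\gtrsim1$ this follows from \eqref{growth}. For small $rR$ we have $|\rho_r-\bar\rho|\le\delta=CR(rR)^\beta$ on $B_R$, and $\nabla\rho_r$ is close to $\nabla\bar\rho$ there. On $\{|\bar\rho|\le2\delta\}$ each weight has integral $O(R^{n-1}\delta^{1/2})$. On $\{\bar\rho>2\delta\}$ the difference is $O(\delta\bar\rho^{-3/2})$, which gives the same bound. This proves \eqref{weights}. The shell therefore contributes $O\bigl(((rR)^a+(rR)^\gamma)R^{-1/2}\bigr)$ in $C^3(B_{1/4})$. The sum over the shells is $O(r^a)$.
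\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
On $H$ we have $\cP_r\ell=0$. On $\Omega$ we have $|\nabla\ell|\lesssim r^{-\alpha}|u|_*$ and $\cP x_i\in Z^\gamma$. Hence
\begin{equation}\label{affine}
\|\cP_r\ell\|_{2+\gamma,\gamma-\frac12}\lesssim r^{\gamma-\alpha}|u|_*
\end{equation}
on the rescaled domain. By \eqref{growth} and $\alpha<\frac12$, every derivative of $\cP_r((1-\eta)v)$ is bounded by $C|u|_*$ on $B_{1/4}$.

Put $v_1=\eta v$ and $m=\tilde\eta\,\omega_r\rho_r^{-1/2}$, where $\tilde\eta\in C_c^\infty(B_{3/4})$ equals one on $B_{1/2}$. Then $m$ is bounded in $C^{2+\beta}$. On $B_{1/4}$, the function $\cP_rv_1-m\Lambda v_1$ is the sum of $v_1$ times a smooth function and
\[
-c_n\int\bigl(v_1(\cdot+y)-v_1\bigr)\bigl(m(\cdot+y)-m\bigr)\,|y|^{-n-1}dy .
\]
Take at most two derivatives of the product. One factor carries at most one derivative and is $O(|y|)$ in $C^\gamma$. The other is $O(|y|^{\beta-\gamma})$ in $C^\gamma$. So the integral converges in $C^{2+\gamma}$ and is bounded by $C\|v_1\|_{C^3}$. This proves i).

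In ii), the convergence of $\rho_{r_j}$ and $v_j$ follows from the Arzel\`a--Ascoli theorem, and $\omega_{r_j}$ tends to a positive constant. The weights $\omega_{r_j}\rho_{r_j}^{-1/2}$ converge in $C^2_{loc}(H)$, and in $L^1_{loc}(\R^n)$ by \eqref{weights}. The tails of the integrals are uniformly small by \eqref{growth}. Together with \eqref{affine}, this gives $\omega_{r_j}^{-1}\cP_{r_j}U_j\to\cP v$ pointwise. By i), $\cP_{r_j}U_j$ is bounded in $C^{2+\alpha}_{loc}(H)$. So it converges in $C^2_{loc}(H)$, and $A_{r_j}U_j\to Av$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{interior}]
Put $M=\|(\lambda+A)u\|_W+|u|_*+\|D^2u\|_{1,\alpha-1}$ and zoom in at $x_0$. By \eqref{scaled} and Lemma \ref{local} i),
\[
\mu\ell+\mu v+a\,\Lambda^3(\eta v)=f_1\ \text{ on }B_{1/4},\qquad a=\rho_r^{3/2}\sim1,\quad\|f_1\|_{C^\alpha(B_{1/4})}\lesssim M .
\]
Test with $\varphi$ and $\nabla\varphi$, and move one derivative off $\Lambda^3=-\Delta\Lambda$. The term $\mu v$ drops out, and we get $|\mu|\,\|\ell\|_{C^1(B_1)}\lesssim M$.

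Let $\eta_\delta=\eta(\cdot/\delta)$ for small $\delta$, and let $a_0=a(0)$. On $\R^n$,
\[
(\mu+1+a_0\Lambda^3)(\eta_\delta v)=\eta_\delta(f_1-\mu\ell+v)+\eta_\delta(a_0-a)\Lambda^3(\eta v)+a_0[\Lambda^3,\eta_\delta](\eta v).
\]
The commutator has order two, and $\|\eta_\delta(a_0-a)\|_{C^\alpha}\lesssim\delta^{1-\alpha}$. So the right-hand side is bounded in $C^\alpha(\R^n)$ by $C\delta^{1-\alpha}[u]+C_\delta M$. For $\re\mu\ge0$ we have $|\mu+1+a_0|\xi|^3|\sim|\mu|+1+|\xi|^3$. The multiplier theorem in H\"older spaces therefore gives
\[
|\mu|\,\|\eta_\delta v\|_{C^\alpha}+\|\eta_\delta v\|_{C^{3+\alpha}}\le C\delta^{1-\alpha}[u]+C_\delta M .
\]
Take the supremum over $x_0$. H\"older quotients of $D^3v$ at distances larger than $c\delta$ are bounded by $C_\delta M$. Hence $[u]\le C\delta^{1-\alpha}[u]+C_\delta M$. Fixing $\delta$ small, we obtain $[u]\lesssim M$ and then $|\lambda|\|u\|_W\lesssim M$. It remains to use $\|D^2u\|_{1,\alpha-1}\le\eps[u]+C_\eps|u|_*$.
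\end{proof}

\begin{proof}[Proof of Lemma \ref{harmonic}]
Subtracting an affine function, we assume $v(0)=0$ and $\nabla v(0)=0$. We first construct $\tilde v\in E(H)$ with $\Delta\tilde v=0$, $\cP\tilde v=0$ and $\tilde v=v$ on $\partial H$. For $n=1$ take $\tilde v=0$.

For $n\ge2$ let $v_R$ be the Poisson integral of the boundary values of $\eta(\cdot/R)\,v$. The function $(x_n)_+^{1/2}|x|^{-n}$ is the Kelvin transform of $(x_n)_+^{1/2}$, so $\Lambda$ annihilates it in $H$. Since $x_n^{-1/2}v_R$ is a superposition of its tangential translates, $\cP v_R=0$. The gradients of the boundary data are bounded in the $C^\alpha$ seminorm, uniformly in $R$. Hence the same holds for $\nabla v_R$, and $[v_R]$ is bounded. A subsequence of $v_R-\partial_nv_R(0)\,x_n$ converges to a function $\tilde v$, and $\cP\tilde v=0$ by dominated convergence.

Now $|v-\tilde v|\lesssim x_n|x|^\alpha$. If $\Delta v=0$, then $v-\tilde v$ is a multiple of $x_n$ by odd reflection. If $\cP v=0$, the same follows from (R2) applied to $x_n^{-1/2}(v-\tilde v)$. In either case $v$ solves both equations.
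\end{proof}

\begin{proof}[Proof of Proposition \ref{fredholm}]
By Lemma \ref{nonlinearity}, $(\lambda+L,\bb)$ is a compact perturbation of $(\omega^{-1}\cM\cP,\partial_\nu)$. By Lemma \ref{maximum} it suffices to show that $(\cP,\partial_\nu):E\to Z\times C^\alpha(\Gamma)$ is Fredholm of index zero. We use the following criterion, which follows from interpolation and the Arzel\`a--Ascoli theorem. A bounded set in $C^{2+\gamma}_{\alpha-1/2}$ is relatively compact in $Z$ if $d^{1/2-\alpha}q\to0$ as $d\to0$, uniformly for $q$ in the set.

\emph{Reduction to $\omega=1$.} Let $\cP^1$ be the operator with $\omega=1$. By Lemma \ref{local} i), $\cP-\omega\cP^1$ is bounded from $E$ to $C^{2+\gamma}_{\alpha-1/2}$. Also
\[
|(\cP-\omega\cP^1)u(x)|\lesssim\|u\|_{C^1}\int_\Omega|x-y|^{\beta-n}\rho(y)^{-\frac12}dy\lesssim\|u\|_{C^1}\,d(x)^{\beta-\frac12}.
\]
So the difference is compact, and we may assume $\omega=1$.

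By classical potential theory in $C^{1+\beta}$ domains \cite{M70}, we have $E=E_D\oplus E_h$. Here $E_D$ consists of the functions that vanish on $\Gamma$, and $E_h$ consists of the harmonic functions in $C^{1+\alpha}(\oO)$. Moreover $\partial_\nu:E_h\to C^\alpha(\Gamma)$ is Fredholm of index zero. We show that $\cP$ is compact on $E_h$ and Fredholm of index zero on $E_D$. Then $(\cP,\partial_\nu)$ is triangular up to a compact operator, and the assertion follows.

\emph{The harmonic part.} Let $u_j$ be bounded in $E_h$. The rescaled functions $v_j$ are harmonic, hence bounded in $C^4(B_{1/2})$. By Lemma \ref{local} i), $\cP u_j$ is bounded in $C^{2+\gamma}_{\alpha-1/2}$. If $d(x_j)\to0$, every limit in Lemma \ref{local} ii) is harmonic. Lemma \ref{harmonic} gives $d(x_j)^{1/2-\alpha}\cP u_j(x_j)\to0$, and the criterion applies.

\emph{The Dirichlet part.} For $u\in E_D$ we have
\[
\Lambda(\rho^{-\frac12}u)=\cP u+u\,\Lambda\rho^{-\frac12}=\cP u+\frac u\rho\,\bigl(p[0]-\cP\rho\bigr).
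\]
The second equality is the first one for $u=\rho$. Since $u/\rho\in C^3_0$ and $p[0]-\cP\rho\in Z^\gamma$, the last term is a compact operator. It remains to show that $u\mapsto\Lambda(\rho^{-1/2}u)$ is a bijection from $E_D$ to $Z$. It is injective by the maximum principle.

Given $q\in Z$, let $\phi$ be its Green potential. For $x_0\in\Omega$ let $z$ be a nearest boundary point and $r=d(x_0)$. Put $\phi_z=\phi-c_z\rho^{1/2}$. By (R1), $|\phi_z|\lesssim|x-z|^{1/2+\alpha}$, and $\Lambda\phi_z=q-c_zp[0]$ is bounded in $Z$. The interior Schauder estimate for $\Lambda$ gives $\|\phi_z(x_0+r\,\cdot)\|_{C^{3+\alpha}(B_{1/4})}\lesssim r^{1/2+\alpha}$. Hence $u=\rho^{1/2}\phi=c_z\rho+\rho^{1/2}\phi_z$ belongs to $E_D$.
\end{proof}

The next lemma is used twice: on $H$ for the Liouville theorem, and on $\Omega$ for the resolvent estimate.

\begin{lemma}\label{blowup}
Let $\re\lambda_j\ge0$, and let $|\lambda_j|\to\infty$ if $D=\Omega$. Suppose that $u_j\in E(D)$, that $|u_j|_*$ is bounded, and that
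\[
\|(\lambda_j+A)u_j\|_W+\|\partial_\nu u_j\|_{C^\alpha(\partial D)}+|\lambda_j|^\kappa\|\partial_\nu u_j\|_{C(\partial D)}\to0 .
\]
Zoom in at points $x_j$ with $d(x_j)^{1-\alpha}|D^2u_j(x_j)|\ge c>0$. Then, along a subsequence, $\mu_j\to\mu\in\C\setminus\{0\}$, and $U_j$ converges to a nonzero solution $U\in E(H)$ of \eqref{model}.
\end{lemma}

\begin{proof}
By Lemma \ref{interior}, $[u_j]$ is bounded and
\begin{equation}\label{decay}
|\mu_jU_j|\lesssim\rho_{r_j}^{\alpha-\frac12}.
\end{equation}
Since $|D^2U_j(0)|\ge c$ and $D^3U_j$ is bounded on $B_{1/2}$, the quantity $\sup_{B_{1/2}}|U_j|$ is bounded below. So $\mu_j$ is bounded, and we may assume $\mu_j\to\mu$. In particular $r_j\to0$ if $D=\Omega$. Lemma \ref{local} ii) yields a limit $v$, which is not affine. The gradients $\nabla v_j$ are uniformly H\"older continuous up to the boundary, so their boundary values converge too. On the rescaled boundary, with normal $\nu_j$,
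\begin{equation}\label{bdry}
\nu_j\cdot\nabla U_j=r_j^{-\alpha}(\partial_\nu u_j)(x_j+r_j\,\cdot).
\end{equation}

Suppose $\mu=0$. By \eqref{decay}, a subsequence of $\mu_jU_j=\mu_j\ell_j+o(1)$ converges to an affine function bounded by $Cz_n^{\alpha-1/2}$ on $H$. This function is zero. Hence $\cM\cP v=0$. Lemma \ref{maximum} i) gives $\cP v=0$, and $v$ is harmonic by Lemma \ref{harmonic}. The $C^\alpha$ seminorm of \eqref{bdry} tends to zero. On bounded sets the oscillation of $\nu_j\cdot\nabla\ell_j$ is $O(r_j^{\beta-\alpha})$ if $D=\Omega$, and it is zero if $D=H$. So $\partial_nv$ is a constant $c'$ on $\partial H$. The even reflection of $v-c'z_n$ is harmonic with subquadratic growth. Thus $v$ is affine, a contradiction.

Hence $\mu\ne0$. Now $\ell_j$ is bounded by \eqref{decay}, and $U_j$ converges along a subsequence. Since $r_j^{-\alpha}=|\lambda_j/\mu_j|^\kappa$, the right-hand side of \eqref{bdry} tends to zero. So the limit solves \eqref{model}.
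\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
By Lemma \ref{local} i), $U=-\mu^{-1}AU\in W(H)$. Since $\nabla U$ is H\"older continuous, it follows that
\begin{equation}\label{bounded}
|U|\lesssim[U]\,(1+x_n)^{\alpha-\frac12}.
\end{equation}
In particular, no nonzero solution is affine. Suppose $U\ne0$.

\emph{Step 1: reduction to one tangential frequency.} This step is void for $n=1$. It adapts a classical argument of Beurling on the spectrum of bounded functions. Choose $\xi\in\R^{n-1}$ in the support of the Fourier transform of $U(\cdot,x_n)$, for some $x_n$. Let $\hat\psi_j\in C_c^\infty(B_{1/j}(\xi))$ equal one near $\xi$. The tangential convolutions $\psi_j*U$ are nonzero solutions of \eqref{model} in $E(H)$. Let $u_j$ be their multiples with $|u_j|_*=1$, and apply Lemma \ref{blowup} with $D=H$ and $\lambda_j=\mu$. We find $r_j\to r\in(0,\infty)$ and a nonzero solution of \eqref{model} with parameter $\mu r^{3/2}$.

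By Lemma \ref{interior} and \eqref{bounded}, the $U_j$ are uniformly bounded. Their tangential spectra shrink to the point $r\xi$. A bounded function with a one-point spectrum is a pure exponential. After renaming, we may therefore assume that $U$ is $e^{i\xi\cdot x'}$ times a function of $x_n$. The same then holds for $q=\cP U$.

\emph{Step 2: the first factor.} We have $\cM q=-\mu U$. By \eqref{bounded} and Lemma \ref{maximum} i), $|q|+x_n|\nabla q|\lesssim x_n^\sigma$ for every $\sigma\in[\alpha-\frac12,0)$. We use $\sigma=-\frac18$ near $x_n=0$, and $\sigma=\alpha-\frac12<-\frac14$ near infinity. The boundary terms $x_n^{3/2}\bar q\,\partial_nq$ then vanish at both ends, and
\begin{equation}\label{energy}
\int_0^\infty x_n^{\frac32}|\nabla q|^2\,dx_n=-\mu\int_0^\infty U\bar q\,x_n^{-\frac12}\,dx_n .
\end{equation}

\emph{Step 3: the second factor.} Let $\cP^\eps$ denote $\cP$ with the integral restricted to $|x-y|>\eps$. We claim that $|\cP^\eps U|\lesssim x_n^{\alpha-1/2}$ uniformly in $\eps$. Write
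\[
U(y)-U(x)=\nabla'U(x)\cdot(y'-x')+\partial_nU(x)(y_n-x_n)+O(|x-y|^{1+\alpha}).
\]
The first term contributes nothing, by symmetry in $y'$. The last contributes $O(x_n^{\alpha-1/2})$. The middle term contributes $O(|\partial_nU(x)|\,x_n^{-1/2})$, and $|\partial_nU|\lesssim x_n^\alpha$ by the Neumann condition. This proves the claim.

Since $\alpha<\frac14$, the function $x_n^{\alpha-1}(1+x_n)^{\alpha-1/2}$ is integrable on $(0,\infty)$. Dominated convergence and symmetrization give, with $x=(0,x_n)$,
\[
\int_0^\infty\bar Uq\,x_n^{-\frac12}dx_n=\lim_{\eps\to0}\frac{c_n}2\int_0^\infty\!\!\int_{H\setminus B_\eps(x)}\frac{|U(x)-U(y)|^2}{|x-y|^{n+1}}\,(x_ny_n)^{-\frac12}\,dy\,dx_n\ge0 .
\]
The real part of \eqref{energy} now shows $\nabla q=0$. Hence $\mu U=-\cM q=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{resolvent}]
We first prove \eqref{re} with $(A,\partial_\nu)$ in place of $(L,\bb)$, for $\re\lambda\ge0$ and large $|\lambda|$. If it fails, there are $|\lambda_j|\to\infty$ and $u_j$ for which the left-hand side equals one and the data norms tend to zero. By \eqref{interp}, $\|u_j\|_{C^1}\to0$. By Lemma \ref{interior}, $\|D^2u_j\|_{0,\alpha-1}$ is bounded below. Lemma \ref{blowup} then contradicts Proposition \ref{liouville}.

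Next we absorb the lower order terms. By compactness,
\[
\|(L-A)u\|_W+\|u\|_{C^\alpha(\Gamma)}\le\eps\|u\|_E+C_\eps\|u\|_W .
\]
By \eqref{interp} with $s=|\lambda|^{-2/3}$,
\[
|\lambda|^\kappa\|u\|_{C(\Gamma)}\lesssim|\lambda|^{\kappa-\frac23}\bigl(|\lambda|\|u\|_W+\|u\|_E\bigr).
\]
Replacing $\lambda$ by $\lambda+1$ costs only $\|u\|_W$. So \eqref{re} holds for $(L,\bb)$ when $\re\lambda\ge-1$ and $|\lambda|$ is large. The operator is then injective, and it is invertible by Proposition \ref{fredholm}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{maxreg}]
\emph{Step 1.} Let $\sigma\ge-1$ be such that $\cR$ exists on the whole line $\re\lambda=\sigma$. We show that the Fourier multiplier $\cR(\sigma+is)$ maps $Y^\theta(\R)$ to $X^\theta(\R)$. Since $\cR'(\lambda)=-\cR(\lambda)(\cR(\lambda)\,\cdot\,,0)$, the operators $\lambda\cR'$ and $\lambda^2\cR''$ also obey \eqref{re}. Decompose data of norm one into Littlewood--Paley pieces in time, indexed by $j\ge0$. Then
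\[
\|f_j\|_W+\|g_j\|_{C^\alpha(\Gamma)}+2^{j\kappa}\|g_j\|_{C(\Gamma)}\lesssim2^{-j\theta}
\]
uniformly in $t$. Use the left-hand side as the norm on the data, and $2^j\|\cdot\|_W+\|\cdot\|_E$ as the norm on $E$. Two integrations by parts show that the multiplier, cut off to the $j$th frequency band, has a kernel of operator norm at most $C2^j(1+2^j|t|)^{-2}$. By Bernstein's inequality and \eqref{interp}, the images $u_j$ satisfy \eqref{dyadic} with $\theta$ in place of $\theta'$. Hence $\sum_ju_j\in X^\theta(\R)$.

\emph{Step 2.} Extend $(f,g)\in Y_0^\theta$ by zero to $t<0$ and as a constant to $t>T$, and cut it off between $t=1$ and $t=2$. The norm of this extension does not depend on $T\le1$. Apply Step 1 with $\sigma=\lambda_0$ to $e^{-\sigma t}(f,g)$, and multiply the result by $e^{\sigma t}$. This gives a solution on $\R$. Since $\cR$ is holomorphic and polynomially bounded for $\re\lambda\ge\lambda_0$, the solution vanishes for $t\le0$ by the Paley--Wiener theorem. So it belongs to $X_0^\theta$.

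Finally, let $u\in X_0^\theta$ and $\cL u=0$. Extend $u$ to a compactly supported element of $C^1(\R;W)\cap C(\R;E)$ that vanishes for $t\le0$. Then $\cL u$ is supported in $[T,\infty)$. Taking Laplace transforms and using the Paley--Wiener theorem again, we see that the same is true for $u$.
\end{proof}

It remains to locate the spectrum for the penny-shaped crack.

\begin{proof}[Proof of Lemma \ref{spectrum}]
By Propositions \ref{fredholm} and \ref{resolvent} and the analytic Fredholm theorem, $\cR$ is meromorphic, with finitely many poles in $\re\lambda\ge-1$. Let $E_\bb=\{u\in E\mid\bb u=0\}$ and $\langle f,\tilde f\rangle=\int_\Omega f\,\overline{\tilde f}\,\rho^{-1/2}$. We compute the form $\cE(u,\tilde u)=\langle\cP u,\tilde u\rangle$ on $E_\bb$.

The Green function of $\Lambda$ in the ball is \cite{BGR61}
\[
G(x,y)=c\,|x-y|^{1-n}\int_0^{4\rho(x)\rho(y)/|x-y|^2}s^{-\frac12}(1+s)^{-\frac n2}\,ds .
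\]
As $x\to z\in\Gamma$, the quotient $G(x,y)/\rho(x)^{1/2}$ tends to $c_0\,\rho(y)^{-1/2}P(y,z)$, where $c_0>0$ and $P$ is the classical Poisson kernel. This limit is the Martin kernel, and $\Lambda$ annihilates it in the ball. Hence $\cP=0$ on $E_h$.

Write $u=u_D+u_h\in E_D\oplus E_h$ and $q=\cP u$. Then $\rho^{-1/2}u_D$ is the Green potential of $q$, and
\[
\partial_\nu u_D(z)=c_0\int_\Omega P(y,z)\,q(y)\,\rho(y)^{-\frac12}\,dy .
\]
Indeed, the left-hand side is the number $c_z$ of (R1). The formula for $c_z$ is clear if $q$ has compact support. It extends to $q\in Z$ by truncation and (R1) with $a=\alpha/2$.

Let $u|_\Gamma=\sum_lg_l$ be the expansion into spherical harmonics of degree $l$. For $n=1$ only $l=0,1$ occur. The condition $\bb u=0$ means $\partial_\nu u_D=\sum_l(l-1)g_l$. Therefore
\begin{equation}\label{form}
\cE(u,\tilde u)=\iint G(x,y)\,q(x)\,\overline{\tilde q(y)}\,dx\,dy+c_0^{-1}\sum_{l\ge0}(l-1)\,(g_l,\tilde g_l)_{L^2(\Gamma)} .
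\end{equation}
So $\cE$ is Hermitian, and $\cE(u,u)\ge0$ if $g_0=0$.

The function $u_1=1-\rho$ lies in $E_\bb$, and $\cP u_1=-p_0$. Thus $\cE(u_1,u_1)<0$, and $\cE(u_1,u)=0$ whenever $\langle u,1\rangle=0$. For such $u$, the function $u-g_0u_1$ has boundary mean zero. Hence
\begin{equation}\label{positive}
\cE(u,u)=\cE(u-g_0u_1,u-g_0u_1)-|g_0|^2\,\cE(u_1,u_1)\ge0\qquad\text{if }\langle u,1\rangle=0 .
\end{equation}
If $u\in E_\bb$ and $Lu$ is bounded, Lemma \ref{maximum} ii) gives $|q|+\rho|\nabla q|\lesssim\rho^{-1/8}$. We may then integrate by parts:
\begin{equation}\label{parts}
\langle Lu,1\rangle=0,\qquad\langle Lu,q\rangle=\int_\Omega\rho^{\frac32}|\nabla q|^2 .
\end{equation}

Let $(\lambda+L)u=0$ with $u\in E_\bb$ and $\re\lambda\ge0$. If $\lambda\ne0$, then \eqref{parts} gives $\langle u,1\rangle=0$ and $\lambda\,\cE(u,u)+\int\rho^{3/2}|\nabla q|^2=0$. By \eqref{positive}, $q$ is constant, and so $u=0$. If $\lambda=0$, then $q$ is constant by \eqref{parts}. After subtracting a multiple of $u_1$ we have $q=0$. Then $u_D=0$ and $g_l=0$ for $l\ne1$. So the kernel of $L$ on $E_\bb$ is $\cN$.

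Suppose finally that $u\in E_\bb$ and $Lu=\xi\in\cN$. By \eqref{parts}, $\langle\xi,1\rangle=0$. So $\xi$ is linear and $\cP\xi=0$. Then $\int\rho^{3/2}|\nabla q|^2=\langle\xi,q\rangle=\cE(\xi,u)=0$, and hence $\xi=0$. Comparing coefficients in the Laurent series of $\cR$ now shows that the pole at $0$ is simple and that its residue takes values in $\cN$. There are no other poles in $\re\lambda\ge0$, so a suitable $\sigma_0$ exists.
\end{proof}

\end{document}
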